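\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{openlemma}{Openness Lemma}
\newtheorem*{speclemma}{Specialization Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\re}{\operatorname{Re}}

\numberwithin{equation}{section}

\begin{document}

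\title[The Stein property for stability conditions]{The Stein Property for Spaces of Stability Conditions on Triangulated Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cD$ be any triangulated category, equipped with a surjection from its Grothendieck group to a lattice of rank $n$, and consider the complex manifold of Bridgeland stability conditions on $\cD$ that have the support property. We prove that each of its connected components is Stein, and that this remains true after dividing by $\bC$ or by any group of autoequivalences that acts on the lattice through a finite group. It follows that the homology of the manifold vanishes in degrees $n$ and higher, a bound that cannot be improved, and that holomorphic families of stability conditions obey the extension theorems of Hartogs and Bochner.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

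In this paper we prove that every connected component of the space of Bridgeland stability conditions on an arbitrary triangulated category is a Stein manifold.

The space $\Stab(\cD)$ was introduced by Bridgeland (\cite{Bri07}), who showed that the central charge makes it a complex manifold spread over a vector space; we use the now standard version of the definition, which includes the support property of Kontsevich--Soibelman (\cite{KS08}). The global structure of this manifold has been studied for the most part one category at a time. It is known for curves (\cite{Okd06}, \cite{Mac07}), for the $A_2$ and Kronecker quivers (\cite{BQS20}, \cite{DK19}), and, up to a choice of components, for categories attached to marked surfaces, where one obtains spaces of quadratic differentials (\cite{BS15}, \cite{HKK17}). For a K3 surface, a distinguished component is a covering of an explicit period domain (\cite{Bri08}). In such cases one can hope to read off the Stein property from the description. Whether it holds in general has, to our knowledge, been open.

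There are two reasons for wanting to know. The first is topological. It is widely expected that the components of $\Stab(\cD)$ are contractible in many situations of interest, but the known cases, such as the theorem of Qiu--Woolf (\cite{QW18}), depend on strong finiteness hypotheses or on detailed knowledge of the stable objects. The Stein property gives a restriction on homology that requires neither. The second concerns existence. Mirror symmetry predicts that certain explicit holomorphic families of central charges lift to $\Stab(\cD)$ (see \cite{Bri09}), while constructions usually produce a lift only over part of the parameter space. If the target is Stein, such a lift continues to every larger domain to which all holomorphic functions continue.

Our proof rests on the best constant in the support property,
\[
c(\sigma)=\inf\Bigl\{\frac{|Z_\sigma(E)|}{\|v(E)\|} \Bigm| \text{$E$ is $\sigma$-semistable}\Bigr\}.
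\]
This constant bounds from below the distance over which $\sigma$ can be deformed, and we show that $-\log c$ is plurisubharmonic. The difficulty is that the infimum need not be attained: it may be approached by larger and larger objects that stay semistable on smaller and smaller sets. We therefore replace $|Z_\sigma(E)|$ by $|Z_\sigma(E)|^s$ with $s>1$. The modified infimum is attained, and only by stable objects; these persist under deformation, and the result follows on letting $s$ decrease to $1$.

The closest earlier arguments that we know concern flat surfaces. Mondello (\cite{Mon17}) builds strictly plurisubharmonic functions on strata of abelian differentials from bases of short saddle connections, and Gendron (\cite{Gen20}) applies the maximum principle to shortest saddle connections to exclude complete subvarieties from these strata. The auxiliary function of Section \ref{invariant} is Mondello's, transcribed for triangulated categories. Functions of this kind see only the objects of small mass, however, whereas the support property also constrains objects of arbitrarily large mass; this is why the function $c$ is needed. The comparison of an object with its Jordan--H\"older factors, which we use throughout, is also the mechanism by which the support property is propagated in \cite{KS08} and \cite{BMS16}.

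Section \ref{definitions} recalls the stability manifold, its deformation theorem and the groups that act on it. Section \ref{finiteness} contains two lemmas on the variation of semistable objects, which we use in Section \ref{functions} to construct plurisubharmonic functions. The main result, Theorem \ref{stein}, is proved in Section \ref{steinsection}. In Section \ref{applications} we deduce the bound on homology, the extension theorems, and some consequences for families with monodromy.

\section{The Stability Manifold: Deformations and Symmetries}\label{definitions}

This section fixes our conventions and records the form of the deformation theorem that we need.

\subsection{Notation and Definition of the Manifold}

Let $\cD$ be an essentially small triangulated category, $\Lambda$ a free abelian group of rank $n\geq 1$, and
\[
v\colon K_0(\cD)\longrightarrow\Lambda
\]
a surjective homomorphism. Choose a Euclidean norm $\|\cdot\|$ on $\Lambda_\bR$, and let $\ell>0$ be the least norm of a nonzero element of $\Lambda$. We give $V=\Hom(\Lambda,\bC)$ the Hermitian norm $|W|^2=\sum_j|W(e_j)|^2$, where $(e_j)$ is an orthonormal basis of $\Lambda_\bR$. Thus $|W(x)|\leq |W|\,\|x\|$ for $x\in\Lambda_\bR$. We abbreviate $W(v(E))$ to $W(E)$.

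\begin{defn}(\cite{Bri07}, \cite{KS08})
A \emph{stability condition} $\sigma$ consists of an element $Z_\sigma\in V$ and strictly full additive subcategories $\cP_\sigma(\phi)\subset\cD$, $\phi\in\bR$, whose nonzero objects are called \emph{$\sigma$-semistable of phase $\phi$}, subject to the following conditions.
\begin{enumerate}
\item $Z_\sigma(E)\in\bR_{>0}\,e^{i\pi\phi}$ if $E$ is semistable of phase $\phi$.
\item $\cP_\sigma(\phi+1)=\cP_\sigma(\phi)[1]$, and $\Hom(\cP_\sigma(\phi),\cP_\sigma(\phi'))=0$ if $\phi>\phi'$.
\item Every nonzero object has a finite filtration by exact triangles whose factors, the \emph{Harder--Narasimhan (HN) factors}, are semistable of strictly decreasing phases.
\item (Support property.) The number
\begin{equation}\label{defc}
c(\sigma)=\inf\bigl\{|Z_\sigma(E)|/\|v(E)\| \bigm| \text{$E$ is $\sigma$-semistable}\bigr\}
\end{equation}
is positive.
\end{enumerate}
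We write $\Stab$ for the set of stability conditions and $p\colon\Stab\to V$ for the map $\sigma\mapsto Z_\sigma$.
\end{defn}

By the support property, for each $R$ the $\sigma$-semistable objects with $|Z_\sigma(E)|\leq R$ have only finitely many classes $v(E)$. Moreover,
\begin{equation}\label{gap}
|Z_\sigma(E)|\geq \ell\, c(\sigma)\quad\text{for all $\sigma$-semistable $E$.}
\end{equation}
Each $\cP_\sigma(\phi)$ is an abelian category (\cite{Bri07}, Lemma 5.2), whose short exact sequences are the exact triangles with all three terms in $\cP_\sigma(\phi)$. Its simple objects are called \emph{$\sigma$-stable}. Since $|Z_\sigma|$ is additive on $\cP_\sigma(\phi)$, Equation \eqref{gap} shows that every semistable object has a finite Jordan--H\"older filtration with stable factors.

Let $\phi^+_\sigma(E)$ and $\phi^-_\sigma(E)$ be the largest and smallest phases of the HN factors of a nonzero object $E$, and put
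\[
d(\sigma,\tau)=\sup_{E\neq 0}\,\max\bigl\{|\phi^+_\sigma(E)-\phi^+_\tau(E)|,\ |\phi^-_\sigma(E)-\phi^-_\tau(E)|\bigr\}\in[0,\infty].
\]
The generalized metric $d(\sigma,\tau)+|Z_\sigma-Z_\tau|$ defines a Hausdorff topology on $\Stab$.

\subsection{The Deformation Theorem}

The first part of the next statement is due to Bridgeland; the second is its effective form.

\begin{thm}\label{deformation}
\textup{(\cite{Bri07}; \cite{BMS16}, Proposition A.5; \cite{Bay19})}
\begin{enumerate}
\item The map $p\colon\Stab\to V$ is a local homeomorphism.
\item Let $\sigma\in\Stab$, and let $Q$ be a quadratic form on $\Lambda_\bR$ that is negative definite on $\ker Z_\sigma$ and nonnegative on the classes of $\sigma$-semistable objects. Let $U$ be the connected component containing $Z_\sigma$ of the set of $W\in V$ such that $Q$ is negative definite on $\ker W$, and let $\cU$ be the connected component of $p^{-1}(U)$ containing $\sigma$. Then $\cU\to U$ is a covering map, and $Q$ is nonnegative on the classes of $\tau$-semistable objects for every $\tau\in\cU$.
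\end{enumerate}
\end{thm}

We give $\Stab$ the complex structure for which $p$ is locally biholomorphic. Since $\Stab$ is Hausdorff, two continuous lifts along $p$ of a map with connected source coincide as soon as they agree at one point. We will refer to this fact as \emph{uniqueness of lifts}. Write $B(W,r)\subset V$ for the open ball with center $W$ and radius $r$.

\begin{cor}\label{balls}
For every $\sigma\in\Stab$, the map $p$ has a unique continuous section
\[
s_\sigma\colon B\bigl(Z_\sigma,c(\sigma)\bigr)\longrightarrow\Stab
\]
with $s_\sigma(Z_\sigma)=\sigma$. The function $c$ is continuous.
\end{cor}

\begin{proof}
Put $Q(x)=|Z_\sigma(x)|^2-c(\sigma)^2\|x\|^2$; this form is nonnegative on the classes of $\sigma$-semistable objects. If $|W-Z_\sigma|<c(\sigma)$ and $0\neq x\in\ker W$, then
\[
|Z_\sigma(x)|=|(Z_\sigma-W)(x)|<c(\sigma)\|x\|,
\]
so $Q(x)<0$. Hence the ball lies in the set $U$ of Theorem \ref{deformation}, and, being simply connected, it lifts to $\cU$.

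Let $\tau=s_\sigma(W)$. Every $\tau$-semistable object $E$ satisfies $Q(v(E))\geq 0$, that is, $|Z_\sigma(E)|\geq c(\sigma)\|v(E)\|$. Therefore
\begin{equation}\label{lipschitz}
c(\tau)\geq c(\sigma)-|W-Z_\sigma|.
\end{equation}
If $|W-Z_\sigma|<c(\sigma)/2$, it follows that $Z_\sigma\in B(W,c(\tau))$. Uniqueness of lifts, applied to the segment from $W$ to $Z_\sigma$, gives $s_\tau(Z_\sigma)=\sigma$. We may then exchange $\sigma$ and $\tau$ in \eqref{lipschitz}, and we obtain $|c(\tau)-c(\sigma)|\leq|W-Z_\sigma|$.
\end{proof}

\subsection{The Two Group Actions}

Let $\Aut_\Lambda(\cD)$ be the group of isomorphism classes of exact autoequivalences $\Phi$ such that $v\circ\Phi=\Phi_\Lambda\circ v$ for some $\Phi_\Lambda\in\GL(\Lambda)$. This group and the additive group $\bC$ act on $\Stab$ by
\begin{align*}
Z_{\Phi\sigma}&=Z_\sigma\circ\Phi_\Lambda^{-1}, & \cP_{\Phi\sigma}(\phi)&=\Phi\bigl(\cP_\sigma(\phi)\bigr),\\
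Z_{t\cdot\sigma}&=e^{i\pi t}Z_\sigma, & \cP_{t\cdot\sigma}(\phi)&=\cP_\sigma(\phi-\re t).
\end{align*}
The two actions are holomorphic and commute. The action of $\bC$ is free and does not change the set of semistable objects, and $2\in\bC$ acts as the shift $[-2]$.

\section{The Openness and Specialization Lemmas}\label{finiteness}

We will need to compare the semistable objects of nearby stability conditions. The two lemmas below are of a standard kind (compare Section 9 of \cite{Bri08}); we give proofs because we need them with no hypotheses on $\cD$ or on the classes involved. Both come from the following observation.

\begin{lemma}\label{thin}
Given $\sigma\in\Stab$ and $R>0$, there is $\epsilon\in(0,1/3)$ with the following property. If $F_1,\dots,F_k$ are $\sigma$-semistable objects whose phases lie in an interval of length $\epsilon$, and if $|\sum_jZ_\sigma(F_j)|\leq R$, then all the $F_j$ have the same phase.
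\end{lemma}

\begin{proof}
The $\sigma$-semistable objects $F$ with $|Z_\sigma(F)|\leq 2R$ have finitely many classes, so their phases lie in finitely many cosets of $2\bZ$. Choose $\epsilon\in(0,1/3)$ smaller than every positive difference of two such phases. If the phases of the $F_j$ lie in $[a,a+\epsilon]$, then $\re\bigl(e^{-i\pi a}Z_\sigma(F_j)\bigr)\geq\frac12|Z_\sigma(F_j)|$. Summing gives $\sum_j|Z_\sigma(F_j)|\leq 2R$, and the choice of $\epsilon$ forces the phases to be equal.
\end{proof}

\begin{openlemma}
If $E$ is $\sigma$-stable, then $E$ is $\tau$-semistable for all $\tau$ in a neighborhood of $\sigma$.
\end{openlemma}

\begin{proof}
Let $\phi$ be the phase of $E$, and take $\epsilon$ as in Lemma \ref{thin} with $R=|Z_\sigma(E)|$. Suppose that $d(\sigma,\tau)<\epsilon/4$ and that $E$ is not $\tau$-semistable. The first step of the HN filtration of $E$ for $\tau$ gives an exact triangle
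\[
A\longrightarrow E\longrightarrow B
\]
with $A$ and $B$ nonzero. The numbers $\phi^\pm_\tau(A)$ and $\phi^\pm_\tau(B)$ are within $\epsilon/4$ of $\phi$, and hence $\phi^\pm_\sigma(A)$ and $\phi^\pm_\sigma(B)$ are within $\epsilon/2$ of $\phi$. Lemma \ref{thin} applies to the HN factors of $A$ and $B$ for $\sigma$, taken together, and shows that they have a common phase. Their central charges add up to $Z_\sigma(E)$, so this phase is $\phi$. The triangle is therefore a short exact sequence in $\cP_\sigma(\phi)$, which contradicts the stability of $E$.
\end{proof}

\begin{speclemma}
Given $\sigma\in\Stab$ and $R>0$, there are a neighborhood $N$ of $\sigma$ and a finite set $\Sigma\subset\Lambda$ such that, whenever $\tau\in N$ and $E$ is a $\tau$-semistable object with $|Z_\tau(E)|\leq R$, the object $E$ is $\sigma$-semistable and $v(E)\in\Sigma$.
\end{speclemma}

\begin{proof}
Choose $N$ so that $c\geq c(\sigma)/2$ on $N$. For $\tau$ and $E$ as in the statement we then have $\|v(E)\|\leq 2R/c(\sigma)$, which confines $v(E)$ to a finite set $\Sigma$. It also gives $|Z_\sigma(E)|\leq R'$, where $R'=2R|Z_\sigma|/c(\sigma)$. Take $\epsilon$ as in Lemma \ref{thin} for $\sigma$ and $R'$, and shrink $N$ so that $d(\sigma,\tau)<\epsilon/2$ on $N$. The HN factors of $E$ for $\sigma$ then have phases in an interval of length $\epsilon$, so there is only one of them.
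\end{proof}

\section{Plurisubharmonic Functions}\label{functions}

We now construct three kinds of plurisubharmonic functions on $\Stab$. Only the first is needed for the Stein property; the other two will be used in Section \ref{applications}.

\subsection{The Support Constant}

Fix a real number $s>1$. For $0\neq x\in\Lambda$, the function
\[
h_x(\tau)=\log\|x\|-s\log|Z_\tau(x)|
\]
is pluriharmonic wherever $Z_\tau(x)\neq 0$. Define
\[
F_s(\tau)=\sup\bigl\{h_{v(E)}(\tau)\bigm|\text{$E$ is $\tau$-semistable}\bigr\}.
\]

\begin{prop}\label{penalized}
The function $F_s$ is, locally on $\Stab$, the maximum of finitely many pluriharmonic functions. In particular, it is continuous and plurisubharmonic.
\end{prop}

\begin{proof}
If $E$ is $\tau$-semistable, then $\|v(E)\|\leq|Z_\tau(E)|/c(\tau)$, and so
\begin{equation}\label{decay}
h_{v(E)}(\tau)\leq-\log c(\tau)-(s-1)\log|Z_\tau(E)|.
\end{equation}
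A lower bound for the left-hand side thus gives an upper bound for $|Z_\tau(E)|$, and leaves only finitely many possibilities for $v(E)$. It follows that $F_s(\tau)$ is finite and that the supremum is attained. Call a $\tau$-semistable object \emph{$\tau$-extremal} if it attains the supremum; the $\tau$-extremal objects have finitely many classes.

\begin{claim}\label{extremal}
Every $\tau$-extremal object is $\tau$-stable.
\end{claim}

\begin{proof}
Let $E$ be $\tau$-semistable, with Jordan--H\"older factors $E_1,\dots,E_k$, and suppose $k\geq2$. Put $M=\exp F_s(\tau)$ and $m_j=|Z_\tau(E_j)|>0$. The factors have the same phase, so $|Z_\tau(E)|=\sum_jm_j$. Since $s>1$,
\[
\|v(E)\|\leq\sum_j\|v(E_j)\|\leq M\sum_jm_j^s<M\Bigl(\sum_jm_j\Bigr)^s=M\,|Z_\tau(E)|^s.
\]
Hence $E$ is not extremal.
\end{proof}

Now fix $\sigma$, let $T$ be the finite set of classes of $\sigma$-extremal objects, and put $H=\max_{x\in T}h_x$. We will show that $F_s=H$ near $\sigma$.

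Choose one $\sigma$-extremal object in each class of $T$. By Claim \ref{extremal} and the Openness Lemma, these objects are $\tau$-semistable for all $\tau$ near $\sigma$. On a sufficiently small neighborhood of $\sigma$ we therefore have
\[
F_s(\tau)\geq H(\tau)\geq F_s(\sigma)-1\qquad\text{and}\qquad c(\tau)\geq c(\sigma)/2.
\]
Together with \eqref{decay}, these inequalities give a bound $|Z_\tau(E)|\leq R$, independent of $\tau$ in this neighborhood, for all $\tau$-extremal objects $E$. By the Specialization Lemma, after shrinking the neighborhood, the classes of all these objects lie in one finite set $\Sigma$ of classes of $\sigma$-semistable objects.

If $x\in\Sigma\setminus T$, then $h_x(\sigma)<H(\sigma)$. Shrinking once more, we may assume that $h_x<H$ throughout the neighborhood for each of these finitely many $x$. Every $\tau$-extremal object then has its class in $T$, and so $F_s(\tau)=H(\tau)$.
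\end{proof}

\begin{thm}\label{psh}
The function $-\log c$ is continuous and plurisubharmonic on $\Stab$.
\end{thm}

\begin{proof}
Continuity was proved in Corollary \ref{balls}. By Equation \eqref{gap}, each point of $\Stab$ has a neighborhood $N$ for which there is a constant $m>0$ with $|Z_\tau(E)|\geq m$ for all $\tau\in N$ and all $\tau$-semistable $E$. On $N$ we have
\[
F_s(\tau)+(s-1)\log m=\sup_E\Bigl[\log\frac{\|v(E)\|}{|Z_\tau(E)|}-(s-1)\log\frac{|Z_\tau(E)|}{m}\Bigr],
\]
where $E$ ranges over the $\tau$-semistable objects. The last logarithm is nonnegative. Consequently, as $s$ decreases to $1$, the right-hand side increases to
\[
\sup_E\log\frac{\|v(E)\|}{|Z_\tau(E)|}=-\log c(\tau).
\]
The left-hand side is plurisubharmonic by Proposition \ref{penalized}. By monotone convergence, the continuous function $-\log c$ satisfies the sub-mean value inequality on every closed holomorphic disc in $N$.
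\end{proof}

\subsection{The Extreme Phases of an Object}

\begin{prop}\label{phases}
For each nonzero object $E$, the functions $\tau\mapsto\phi_\tau^+(E)$ and $\tau\mapsto-\phi_\tau^-(E)$ are continuous and plurisubharmonic.
\end{prop}

\begin{proof}
Continuity is built into the topology. Fix $\sigma$, let $E_1\to E\to E'$ be the triangle in which $E_1$ is the first HN factor of $E$, and let $A$ be a $\sigma$-stable subobject of $E_1$ of the same phase. Since $\Hom(A,E'[-1])=0$, the composite $A\to E$ is nonzero. For $\tau$ near $\sigma$ the object $A$ is $\tau$-semistable, by the Openness Lemma, and hence its phase satisfies
\[
\phi_\tau(A)\leq\phi^+_\tau(E),
\]
with equality at $\tau=\sigma$. The left-hand side is a continuous branch of $\pi^{-1}\arg Z_\tau(A)$, so it is pluriharmonic. This gives the sub-mean value inequality for $\phi^+(E)$ on all small discs centered at $\sigma$. For $-\phi^-(E)$, use a stable quotient of the last HN factor in the same way.
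\end{proof}

\subsection{A Function Invariant under Autoequivalences}\label{invariant}

The function $c$ depends on the norm, and so it is not invariant under all of $\Aut_\Lambda(\cD)$. An invariant function is obtained by adapting a construction of Mondello (\cite{Mon17}). Call a tuple $(E_1,\dots,E_n)$ of $\tau$-semistable objects a \emph{$\tau$-frame} if the classes $v(E_j)$ are linearly independent. Frames exist, because the classes of semistable objects generate $\Lambda$. Define
\[
\rho(\tau)=\sup\Bigl\{\sum_{j=1}^n|Z_\tau(E_j)|^{-2}\Bigm|\text{$(E_1,\dots,E_n)$ is a $\tau$-frame}\Bigr\}.
\]
Then $\rho$ is invariant under $\Aut_\Lambda(\cD)$, and $\rho(t\cdot\tau)=|e^{i\pi t}|^{-2}\rho(\tau)$ for $t\in\bC$.

\begin{prop}\label{rho}
Near any point $\sigma$, the function $\rho$ is the maximum of finitely many functions of the form
\begin{equation}\label{localrho}
\tau\longmapsto\sum_{j=1}^n|Z_\tau(x_j)|^{-2},
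\end{equation}
where $x_1,\dots,x_n\in\Lambda$ are linearly independent and all $Z_\sigma(x_j)$ are nonzero.
\end{prop}

\begin{proof}
Suppose that $(G_1,\dots,G_n)$ is a $\tau$-frame with all $|Z_\tau(G_j)|\leq R$. If another $\tau$-frame has an entry $E_i$ with $|Z_\tau(E_i)|>R$, then we may replace $E_i$ by some $G_j$ whose class is outside the span of the remaining entries, and the sum strictly increases. Hence the supremum is attained, and every entry of a maximizing frame satisfies $|Z_\tau(E_i)|\leq R$. In particular, the maximizing frames have finitely many tuples of classes.

Every entry of a maximizing frame is stable. Indeed, if $E_i$ were not stable, one of its Jordan--H\"older factors would have its class outside the span of the remaining entries, and would have a central charge of strictly smaller modulus.

Let $T$ be the set of tuples of classes of maximizing $\sigma$-frames, and choose one such frame for each element of $T$. By the Openness Lemma, these are $\tau$-frames for $\tau$ near $\sigma$. So $\rho$ is bounded below near $\sigma$ by the maximum $H$ of the functions \eqref{localrho} indexed by $T$, and the bound $R$ of the first paragraph can be chosen independently of $\tau$. By the Specialization Lemma, for $\tau$ near $\sigma$ all maximizing $\tau$-frames are $\sigma$-frames whose tuples of classes lie in a fixed finite set. Any of these tuples that is not in $T$ gives a function strictly smaller than $H$ at $\sigma$, and hence near $\sigma$. Therefore $\rho=H$ near $\sigma$.
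\end{proof}

\section{The Stein Property of the Manifold and its Quotients}\label{steinsection}

In this section we prove the main theorem. Standard facts about Stein spaces that we use without comment may be found in \cite{GR79} and \cite{Hor90}.

\subsection{A Criterion for Riemann Domains}

By a \emph{Riemann domain} over $V$ we mean a connected Hausdorff space $Y$ with a local homeomorphism $p\colon Y\to V$. Such a space is a complex manifold, and it is second countable by the Poincar\'e--Volterra theorem. For $y\in Y$, let $\delta(y)\in(0,\infty]$ be the largest radius for which $p$ has a continuous section
\[
s_y\colon B\bigl(p(y),\delta(y)\bigr)\longrightarrow Y
\]
passing through $y$. By uniqueness of lifts, $s_y(W)$ depends continuously on the pair $(y,W)$. If $\delta$ is infinite at some point, then $Y\cong V$; otherwise $\delta$ is continuous. We will use Oka's solution of the Levi problem in the following form, in which the number of sheets may be infinite.

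\begin{thm}\label{oka}
\textup{(\cite{Oka53}; see also \cite{Hor90}, Section 5.4)}
If $\delta$ is finite and $-\log\delta$ is plurisubharmonic, then $Y$ is a Stein manifold.
\end{thm}

The function $-\log c$ is not in general an exhaustion, and Corollary \ref{balls} gives only the inequality $\delta\geq c$. The classical argument with families of discs shows that this is enough.

\begin{lemma}\label{criterion}
Suppose that a Riemann domain $Y$ over $V$ carries a continuous plurisubharmonic function $u$ with $\delta\geq e^{-u}$. Then $Y$ is Stein.
\end{lemma}

\begin{proof}
We may assume that $\delta$ is finite, and we check that $-\log\delta$ is plurisubharmonic. Let $\Delta\subset\bC$ be the closed unit disc, and let $\psi\colon\Delta\to Y$ be a continuous map such that $p\circ\psi$ is complex affine. Let $f$ be a polynomial for which
\begin{equation}\label{boundary}
\delta(\psi(t))\geq|e^{-f(t)}|
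\end{equation}
whenever $|t|=1$. It suffices to prove \eqref{boundary} for all $t\in\Delta$.

Fix $a\in V$ with $|a|<1$, and define
\[
g\colon[0,1]\times\Delta\longrightarrow V,\qquad g(\lambda,t)=p(\psi(t))+\lambda e^{-f(t)}a.
\]
By \eqref{boundary}, the formula $s_{\psi(t)}(g(\lambda,t))$ defines a continuous lift of $g$ on $[0,1]\times\partial\Delta$. Let $M$ be the maximum of $u$ on the compact image of this lift, and choose $\eta>0$ with $\eta\max_\Delta|e^{-f}|<e^{-M}$.

Suppose that $g$ has a continuous lift $\tilde g$ on $[0,\lambda_0]\times\Delta$ with $\tilde g(0,\cdot)=\psi$; this is so for $\lambda_0=0$. Over $\partial\Delta$ it agrees with the lift just constructed. The map $\tilde g(\lambda_0,\cdot)$ is holomorphic in the interior of $\Delta$, so the maximum principle gives $u\leq M$, and hence $\delta\geq e^{-M}$, on its image. The formula
\[
\tilde g(\lambda,t)=s_{\tilde g(\lambda_0,t)}\bigl(g(\lambda,t)\bigr)
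\]
therefore extends the lift to all $\lambda\leq\min(1,\lambda_0+\eta)$. After finitely many steps we have lifted all of $g$.

Now fix $t\in\Delta$. Since $a$ was arbitrary, every segment from $p(\psi(t))$ to a point $W$ of the ball $B\bigl(p(\psi(t)),|e^{-f(t)}|\bigr)$ has a lift starting at $\psi(t)$. Sending $W$ to the endpoint of this lift defines a section of $p$ over the ball. This section is continuous: $p$ is injective on each lifted segment, hence on an open neighborhood of it, and all nearby segments lift into that neighborhood. This proves \eqref{boundary} at $t$.
\end{proof}

\subsection{The Main Theorem}

\begin{thm}\label{stein}
Let $\cD$ be an essentially small triangulated category and $v\colon K_0(\cD)\to\Lambda$ a surjection onto a lattice of rank $n\geq1$.
\begin{enumerate}
\item Every connected component of $\Stab$ is a Stein manifold of dimension $n$, and every connected component of $\Stab/\bC$ is a Stein manifold of dimension $n-1$.
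\item More generally, let $\Gamma\subset\Aut_\Lambda(\cD)$ be a subgroup whose image in $\GL(\Lambda)$ is finite. Then every connected component of $\Gamma\backslash\Stab$ and of $\Gamma\backslash\Stab/\bC$ is a Stein space. These components are manifolds if $\Gamma$ acts trivially on $\Lambda$.
\end{enumerate}
\end{thm}

\begin{proof}
We first treat the case in which $\Gamma$ acts trivially on $\Lambda$; this includes part (1). In this case both $p$ and $c$ are $\Gamma$-invariant.

\begin{claim}\label{quotientdomain}
The space $\Gamma\backslash\Stab$ is Hausdorff, the map $\Stab\to\Gamma\backslash\Stab$ is a covering, and $p$ induces a local homeomorphism $\Gamma\backslash\Stab\to V$.
\end{claim}

\begin{proof}
For $0<r\leq c(\sigma)$, let $N_r(\sigma)$ be the open set $s_\sigma(B(Z_\sigma,r))$ given by Corollary \ref{balls}. By uniqueness of lifts, $\Phi N_r(\sigma)=N_r(\Phi\sigma)$ for $\Phi\in\Gamma$, and $N_r(\sigma)$ and $N_r(\tau)$ are disjoint whenever $\sigma\neq\tau$ and $Z_\sigma=Z_\tau$. Thus $\Gamma N_r(\sigma)$ is a disjoint union of copies of the ball $B(Z_\sigma,r)$, indexed by the orbit of $\sigma$, and its quotient by $\Gamma$ maps homeomorphically to that ball. This proves the last two assertions. Two orbits with different central charges are separated by $p$. Two distinct orbits $\Gamma\sigma$ and $\Gamma\tau$ with the same central charge are separated by $\Gamma N_r(\sigma)$ and $\Gamma N_r(\tau)$, where $r=\min\{c(\sigma),c(\tau)\}$.
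\end{proof}

Each component $Y$ of $\Gamma\backslash\Stab$ is therefore a Riemann domain over $V$. The function $u=-\log c$ descends to $Y$, where it is continuous and plurisubharmonic by Theorem \ref{psh} and satisfies $\delta\geq e^{-u}$ by Corollary \ref{balls}. By Lemma \ref{criterion}, $Y$ is Stein.

Next we divide by $\bC$. Adjoining the shift $[2]$ to $\Gamma$ does not change $\Gamma\backslash\Stab/\bC$, so we may assume that $[2]\in\Gamma$. Then $\bC/2\bZ\cong\bC^*$ acts on $Y$, and $p\colon Y\to V\setminus\{0\}$ is equivariant for scalar multiplication on the target. The action on the target is free and proper, so the same is true of the action on $Y$. Hence $\overline Y=Y/\bC^*$ is a complex manifold of dimension $n-1$, and $Y\to\overline Y$ is a principal $\bC^*$-bundle.

That $\overline Y$ is Stein is now a special case of a theorem of Matsushima--Morimoto (\cite{MM60}); we recall the argument. Let $b_1,b_2,\dots$ be a finite or infinite sequence of distinct points of $\overline Y$ with no accumulation point. The union of the fibers over these points is a closed submanifold of the Stein manifold $Y$, so there is a holomorphic function on $Y$ equal to $k$ on the fiber over $b_k$ for every $k$. Its average over the unit circle has the same property. The average is holomorphic and invariant under the circle, hence under $\bC^*$, and so it descends to $\overline Y$. Thus $\overline Y$ is holomorphically separable and holomorphically convex, that is, Stein.

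Finally, suppose only that $\Gamma$ has finite image in $\GL(\Lambda)$, and let $\Gamma_0$ be the kernel of $\Gamma\to\GL(\Lambda)$. Each component of $\Gamma\backslash\Stab$ or of $\Gamma\backslash\Stab/\bC$ is the quotient of a component of the corresponding space for $\Gamma_0$ by a finite group of automorphisms. The quotient of a Stein manifold by a finite group is a Stein space, and the theorem follows.
\end{proof}

\begin{cor}\label{product}
Every component $X$ of $\Stab$ is $\bC$-equivariantly biholomorphic to $\bC\times(X/\bC)$.
\end{cor}

\begin{proof}
Take $\Gamma$ to be generated by $[2]$ in the preceding proof. The map $X\to X/2\bZ$ is a covering and $X/2\bZ\to X/\bC$ is a principal $\bC^*$-bundle, so $X\to X/\bC$ is a holomorphic principal $\bC$-bundle. Such bundles are classified by $H^1(X/\bC,\cO)$, which vanishes because $X/\bC$ is Stein.
\end{proof}

\begin{remark}
We make no claim that $\Gamma\backslash\Stab$ is Stein when $\Gamma$ has infinite image in $\GL(\Lambda)$. What our method gives in that generality is Theorem \ref{monodromy} below.
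\end{remark}

\section{Homology and Holomorphic Families}\label{applications}

We conclude with three applications. None of them requires any further hypothesis on $\cD$.

\subsection{A Vanishing Theorem for Homology}

\begin{thm}\label{homology}
Every component $X$ of $\Stab$ has the homotopy type of a CW complex of dimension at most $n-1$. In particular,
\[
H_k(\Stab;\bZ)=0\quad\text{for all $k\geq n$,}
\]
and $H_{n-1}(\Stab;\bZ)$ is free.
\end{thm}

\begin{proof}
By Corollary \ref{product}, $X$ is homotopy equivalent to the Stein manifold $X/\bC$, which has complex dimension $n-1$. A Stein manifold of complex dimension $m$ has the homotopy type of a CW complex of dimension at most $m$ (\cite{AF59}; \cite{Mil63}, Section 7).
\end{proof}

\begin{prop}\label{sharp}
For every $n\geq2$, there are $\cD$ and $v$ with $H_{n-1}(\Stab;\bZ)\neq0$.
\end{prop}

\begin{proof}
Let $\cD$ be the bounded derived category of finite-dimensional modules over the semisimple algebra $\bC^{n+1}$, with simple modules $S_0,\dots,S_n$, and let $\Lambda$ be the quotient of $K_0(\cD)$ by the class of $\bigoplus_jS_j$. The HN factors of any object are direct summands of it, so each $S_j$ is semistable for every $\sigma$. Thus $\sigma$ is determined by the numbers
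\[
w_j=\log|Z_\sigma(S_j)|+i\pi\phi_\sigma(S_j),
\]
which satisfy $\sum_je^{w_j}=0$. Conversely, each solution of this equation defines a stability condition, whose semistable objects are the direct sums of shifts of the $S_j$ having a common phase; the support property follows from the triangle inequality. Therefore
\[
\Stab/\bC\cong\{u\in\bC^n\mid 1+e^{u_1}+\dots+e^{u_n}=0\}.
\]
This is the maximal abelian cover of $\{y\in(\bC^*)^n\mid 1+y_1+\dots+y_n=0\}$, the complement of $n$ affine hyperplanes in general position in $\bC^{n-1}$. By a theorem of Hattori (\cite{Hat75}), that complement is homotopy equivalent to the $(n-1)$-skeleton of the torus $(S^1)^n$. So $\Stab$ is homotopy equivalent to the $(n-1)$-skeleton of the tiling of $\bR^n$ by unit cubes, in which the boundary of any cube is a nonzero homology class.
\end{proof}

\begin{remark}
In this example $v$ is not injective. The example therefore says nothing against the expectation of contractibility when $\Lambda=K_0(\cD)$, which we do not settle here.
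\end{remark}

\subsection{Extension of Families}

A continuous family of stability conditions over a complex manifold is holomorphic exactly when its central charge is. Such families extend whenever functions do, and semistability of objects extends with them.

\begin{thm}\label{extension}
Let $M'$ be a connected complex manifold, and let $M\subset M'$ be a nonempty connected open subset such that every holomorphic function on $M$ extends to $M'$. Then every holomorphic map $f\colon M\to\Stab$ extends uniquely to a holomorphic map $f'\colon M'\to\Stab$. If an object $E$ is $f(m)$-semistable for all $m\in M$, then it is $f'(m)$-semistable for all $m\in M'$.
\end{thm}

\begin{proof}
Uniqueness is the identity theorem. Let $X$ be the component of $\Stab$ containing $f(M)$. By Theorem \ref{stein}, we may realize $X$ as a closed submanifold of some $\bC^N$, and it is then the common zero set of a collection of entire functions. The coordinates of $f$ extend to $M'$. The extended map satisfies the equations of $X$ on $M$, hence on $M'$. This gives $f'$.

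For $\epsilon>0$, the set
\[
X_\epsilon=\{\tau\in X\mid\phi^+_\tau(E)-\phi^-_\tau(E)<\epsilon\}
\]
is, by Proposition \ref{phases}, a sublevel set of a continuous plurisubharmonic function on a Stein manifold, so its components are Stein. One of them contains $f(M)$. The preceding argument extends $f$ to a map into that component, and by uniqueness this map is $f'$. Hence $f'(M')\subset X_\epsilon$ for all $\epsilon$, so $\phi^+(E)=\phi^-(E)$ on $f'(M')$.
\end{proof}

By the classical theorems of Riemann, Hartogs and Bochner, respectively, the hypothesis of Theorem \ref{extension} holds in each of the following cases:
\begin{enumerate}
\item $M'\setminus M$ is a closed analytic subset of codimension at least two;
\item $M'$ is a domain in $\bC^k$ with $k\geq2$, the set $M'\setminus M$ is compact, and $M$ is connected;
\item $M=\bR^k+iU$ for a nonempty connected open set $U\subset\bR^k$, and $M'=\bR^k+i\operatorname{conv}(U)$.
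\end{enumerate}

The third case applies to the central charges of algebraic geometry (compare \cite{Bri08} and \cite{BMT14}). Let $S$ be a smooth complex projective variety, let $\cD$ be its bounded derived category of coherent sheaves, and let $v$ be the Chern character modulo numerical equivalence, with image $\Lambda$. For $B,\omega\in N^1(S)_\bR$, put
\[
Z_{B,\omega}(E)=-\int_Se^{-(B+i\omega)}\operatorname{ch}(E).
\]

\begin{cor}\label{tube}
Let $U\subset N^1(S)_\bR$ be a nonempty connected open set. Every continuous family of stability conditions with central charges $Z_{B,\omega}$, defined for all $B$ and all $\omega\in U$, extends uniquely to such a family defined for all $B$ and all $\omega$ in the convex hull of $U$. If the skyscraper sheaves of points are semistable throughout the original family, they are semistable throughout the extended one.
\end{cor}

\begin{proof}
The central charge is holomorphic in $B+i\omega$, so Theorem \ref{extension} applies. The extended family has central charge $Z_{B,\omega}$ by the identity theorem.
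\end{proof}

\subsection{Families with Monodromy}

Let $M$ be a connected complex manifold with universal cover $\widetilde M$, and fix a homomorphism $\pi_1(M)\to\Aut_\Lambda(\cD)$, with no restriction on its image. An equivariant holomorphic map $\widetilde M\to\Stab/\bC$ determines a line bundle $L$ on $M$: pull back the tautological bundle $\cO(-1)$ along $\widetilde M\to\Stab/\bC\to\bP(V)$, and descend it using the linear action of $\Aut_\Lambda(\cD)$ on $V$. The first part of our last theorem is an analogue of Gendron's theorem (\cite{Gen20}) for arbitrary categories.

\begin{thm}\label{monodromy}
\mbox{}
\begin{enumerate}
\item Suppose that $M$ is the complement of a proper closed analytic subset in a compact connected complex manifold, and that $f\colon\widetilde M\to\Stab$ is a nonconstant equivariant holomorphic map. Then $M$ is not compact, and
\[
\inf\bigl\{|Z_{f(m)}(E)|\bigm| m\in\widetilde M,\ \text{$E$ is $f(m)$-semistable}\bigr\}=0.
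\]
\item Suppose that $M$ is compact and that $f\colon\widetilde M\to\Stab/\bC$ is an equivariant holomorphic immersion. Then $L$ is ample; in particular, $M$ is projective.
\end{enumerate}
\end{thm}

\begin{proof}
(1) By Proposition \ref{rho}, $\rho\circ f$ descends to a continuous plurisubharmonic function on $M$. This function is bounded if $M$ is compact, and it is bounded by $n\mu^{-2}$ if the displayed infimum is $\mu>0$. In either case it extends plurisubharmonically to the compact manifold, and so is constant.

Given $m\in\widetilde M$, choose one of the functions \eqref{localrho} that agrees with $\rho$ at $f(m)$ and is at most $\rho$ nearby. Its composite with $f$ has a local maximum at $m$. This composite is the squared norm of the holomorphic map with components $1/Z_{f(\cdot)}(x_j)$, so that map is constant near $m$. The functions $1/Z_\tau(x_j)$ are local coordinates on $\Stab$, and therefore $f$ is locally constant, a contradiction.

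(2) A nonzero vector $W$ in the fiber of $L$ at $m\in\widetilde M$ is the central charge of a representative $\tau$ of $f(m)$, which is unique up to even shifts. Set $\|W\|_L^2=1/\rho(\tau)$. By the homogeneity and invariance of $\rho$, this is a continuous Hermitian metric on $L$ over $M$. If $W(m)$ is a local holomorphic frame, then by Proposition \ref{rho} the weight $-\log\|W(m)\|_L^2$ is locally the maximum of finitely many functions
\[
\log\sum_{j=1}^n|W(m)(x_j)|^{-2}.
\]
Each of these is a potential for the pullback of the Fubini--Study form along
\[
m\longmapsto\bigl[W(m)(x_1)^{-1}:\dots:W(m)(x_n)^{-1}\bigr]\in\bP^{n-1}.
\]
This map is an immersion, since $f$ is an immersion, $\Stab/\bC\to\bP(V)$ is locally biholomorphic, and inversion of the coordinates is biholomorphic where none of them vanishes. The weights are therefore continuous and strictly plurisubharmonic. By Richberg's smoothing theorem (\cite{Ric68}), $L$ also carries a smooth metric with strictly plurisubharmonic weights, and Kodaira's embedding theorem shows that $L$ is ample.
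\end{proof}

\end{document}
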